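\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,enumerate,amsmath,amssymb,amsthm}
\usepackage[british]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fbar}{\overline{\FF}_\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cond}{cond}

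\begin{document}

\title{Symplectic sheaves of small rank and the inverse Galois problem.\\
Almost all symplectic groups of a given odd characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\ell$ be any odd prime. We prove that $\Sp_n(\FF_{\ell^d})$ and the simple group
$\PSp_n(\FF_{\ell^d})$ are Galois groups over~$\QQ$, even regularly, for a set of pairs $(n,d)$,
with $n$ even, of density one.

More precisely, for almost all~$d$ every even $n\ge P(d)\exp((\log d)^{2/3})$ works, where $P(d)$ is
the largest prime factor of~$d$. Thus the dimension may be smaller than the logarithm of the size of
the field. The realisations are obtained by middle convolution from metabelian covers of the line.
The auxiliary primes needed for these covers are found with the help of a recent bilinear estimate
for shifted primes, due to OpenAI.
\end{abstract}

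\section{Introduction}

This article is concerned with the question for which even~$n$, primes~$\ell$ and exponents~$d$ the
group $\PSp_n(\FF_{\ell^d})$ is a Galois group over~$\QQ$. Our goal is to fix the characteristic and to
settle the question for almost all $(n,d)$.

Two methods have been applied to these groups. The first uses compatible systems attached to
automorphic forms, and goes back to \cite{Wi} and \cite{DiWi} for $n=2$. It realises
$\PSp_n(\FF_{\ell^d})$ or $\PGSp_n(\FF_{\ell^d})$ for infinitely many~$d$ when $n$ and~$\ell$ are fixed
(Khare, Larsen and Savin~\cite{KLS}), and for a positive density of~$\ell$ when $n$ and~$d$ are fixed
(Arias-de-Reyna, Dieulefait, Shin and Wiese \cite{partI,partII,partIII}). By~\cite{partI}, the finite
field that appears is a residue field of the projective field of definition of the system. Only a
subfield of that number field is under control, so one cannot aim at a given triple $(n,\ell,d)$.

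The second method is geometric. It is due to Thompson and V\"olklein~\cite{TV} and to Dettweiler and
Reiter~\cite{DR00}; see \cite{DR23,Nes} for recent work on groups of type~$A$. Here the field $\FF_q$
is prescribed, but the general theorems require a dimension of roughly the size of~$q$. For
fixed~$\ell$ this covers $O(X\log X)$ of the pairs with $n,d\le X$. We know of no earlier result that
covers a positive proportion of them.

We follow the second method and lower the dimension from about $\ell^d$ to less than~$d$.
There are three problems to solve.
\begin{enumerate}[(1)]
\item The field $\FF_{\ell^d}$ has to be produced by a sheaf of small rank with few singular points.
For each prime $r\mid d$ we take a prime~$m$ modulo which the order of~$\ell$ is divisible by~$r$. The
numbers of singular points needed for the various~$m$ add up, whereas the degrees~$r$ multiply. The
unwanted part of the order of~$\ell$ is removed by inducing from a Galois cover.

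\item Every large even dimension has to be reached, and the image has to be exactly the symplectic
group. We tensor with the $\ell$-torsion of an elliptic curve and apply a middle convolution. The
result has trivial multiplier, so the alternative between $\PSp_n$ and $\PGSp_n$ does not arise.

\item The primes~$m$ have to be hardly larger than~$r$. Since $m\equiv1\pmod r$, this is far outside
the range of the Bombieri--Vinogradov theorem. We find such primes for almost all~$r$ by a short sieve
argument based on estimates from \cite{OAI} and~\cite{FR}.
\end{enumerate}

\subsection*{Statement of the results}

A finite group is \emph{regular over~$\QQ$} if it is the Galois group of an extension of $\QQ(t)$ in
which $\QQ$ is algebraically closed. This property passes to quotients. By Hilbert's irreducibility
theorem it implies that the group is a Galois group over every number field.

\begin{thm}\label{thm:main1}
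Let $\ell$ be an odd prime. The groups $\Sp_n(\FF_{\ell^d})$ and $\PSp_n(\FF_{\ell^d})$ are regular
over~$\QQ$ for all but $o(X^2)$ of the pairs $(n,d)$ with $n$ even and $n,d\le X$.
\end{thm}

This is part of Corollary~\ref{cor:density}. It follows from the next statement, in which $P(d)$
denotes the largest prime factor of~$d$.

\begin{thm}\label{thm:main2}
Let $\ell$ be an odd prime. For all $d$ outside a set of natural density zero, the group
$\Sp_n(\FF_{\ell^d})$ is regular over~$\QQ$ for every even
$$n\ \ge\ P(d)\exp\big((\log d)^{2/3}\big).$$
\end{thm}

The proof is given in Section~\ref{sec:IGP}. In particular, for any $\alpha>0$ a positive proportion
of all exponents~$d$ occur in every even dimension $n\ge d^{\alpha}$. The geometric part of the proof
is the following criterion, which is established in Sections \ref{sec:group}--\ref{sec:huge}.

\begin{thm}\label{thm:main3}
There is an absolute constant~$C$ with the following property. Let $\ell$ be an odd prime and
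$q=\ell^d$. Let $M>1$ be odd, squarefree and prime to~$\ell$, and assume that in $(\ZZ/M)^\times$
\begin{enumerate}[(i)]
\item the order of~$\ell$ is divisible by~$d$,
\item the order $b$ of~$q$ is squarefree,
\item $-1$ is not a power of~$\ell$.
\end{enumerate}
Let $s(M)$ be the sum of the primes dividing~$M$. Then $\Sp_n(\FF_q)$ is regular over~$\QQ$ for every
even $n\ge C\,b^4s(M)$.
\end{thm}

Theorem~\ref{thm:main3} depends on the classification of finite simple groups through~\cite{GS}.
Theorems \ref{thm:main1} and~\ref{thm:main2} depend in addition on one theorem of the preprint
\cite{OAI}, which we quote as Theorem~\ref{thm:typeII} and do not reprove. Our method says nothing
about $\ell=2$, nor about a fixed~$n$ and large~$d$. In particular, the case $n=2$ remains open.

\subsection*{Conventions}

By a \emph{sheaf} we mean a lisse sheaf of vector spaces over a finite field on a dense open subset
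$U$ of $\PP^1_\QQ$, that is, a representation of $\pi_1(U)$. Its \emph{geometric image} is the image of
$\pi_1(U_{\overline\QQ})$. Its \emph{drop} at a point of $\PP^1(\overline\QQ)$ is the codimension of the
inertia invariants, and its \emph{conductor} $\cond$ is the sum of all drops. For a representation $W$
in characteristic~$\ell$, we obtain $W^{(j)}$ by raising all matrix entries to the power~$\ell^j$.

\section{A symplectic representation of a metabelian group}\label{sec:group}

In this section we construct a cover of the line whose group has a small symplectic representation
with field of definition~$\FF_q$. It plays the role of the rank two sheaves with finite monodromy in
\cite{DR23}. The following notation is kept until the end of Section~\ref{sec:huge}, and up to that
point all implied constants are absolute.

\begin{setup}\label{setup}
\begin{itemize}
\item $\ell$, $d$, $q$, $M$ and $b$ are as in Theorem~\ref{thm:main3}.
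\item $A:=\ZZ/M$ and $H:=\ZZ/4\times\ZZ/b$. We put $\iota:=(1,0)\in H$.
\item $\eta:H\to(\ZZ/M)^\times$ is given by $\eta(i,j)=(-1)^iq^j$. By (iii), its kernel is
$Z:=\langle\iota^2\rangle$.
\item $\Gamma:=A\rtimes H$, where $H$ acts through~$\eta$. The subgroup $Z$ is central in~$\Gamma$.
\end{itemize}
\end{setup}

\begin{lem}\label{lem:W}
There is an absolutely irreducible $\FF_q[\Gamma]$-module $W$ of dimension~$2b$ with the following
properties.
\begin{enumerate}[(a)]
\item $W$ carries a nondegenerate $\Gamma$-invariant alternating form.
\item If $W^{(j)}\cong W$, then $d\mid j$.
\item If $1\ne g\in A$, or if $g\in\Gamma$ has order~$4$ and maps to $\iota^{\pm1}$, then $W^g=0$.
\item If $g\in\Gamma$ has prime order~$p$ and maps to a nontrivial element of $0\times\ZZ/b$, then
$\dim W^g=2b/p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi:A\to\Fbar^\times$ be a faithful character and extend it to $A\times Z$ by
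$\iota^2\mapsto-1$. Let $\overline W$ be the induced representation of~$\Gamma$. Under~$A$ it is the sum
of $2b$ lines with the distinct characters $\psi^u$, $u\in\eta(H)$, and $H/Z$ permutes these lines
simply transitively. Hence $\overline W$ is irreducible. Since $q\in\eta(H)$, we have
$\overline W^{(d)}\cong\overline W$. The Brauer group of $\FF_q$ is trivial, so $\overline W$ has a
model~$W$ over~$\FF_q$.

(a) Since $-1\in\eta(H)$, the module $W$ is self-dual. It therefore has a nondegenerate invariant
form, which is symmetric or alternating. Let $v$ span the line with character~$\psi$. It pairs
nontrivially only with the line with character $\psi^{-1}$, which is spanned by $\iota v$. Now
$0\ne\langle v,\iota v\rangle=\langle\iota v,\iota^2v\rangle=-\langle\iota v,v\rangle$, so the form is
alternating.

(b) Restricting to~$A$ gives $\ell^j\equiv\pm q^i\pmod M$ for some~$i$. The sign is $+$ by~(iii), and
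then $d\mid j$ by~(i).

(c) All the $\psi^u$ are faithful, which settles the first case. In the second case $g^2$ is an
involution in $A\times Z$. As $M$ is odd, $g^2=\iota^2$, and this acts as~$-1$.

(d) The group $\langle g\rangle$ permutes the $2b$ lines freely, so $\overline W$ is a free
$\Fbar[\langle g\rangle]$-module. This argument includes the case $p=\ell$.
\end{proof}

\begin{prop}\label{prop:cover}
For each odd prime $p\mid b$ let an integer $1\le j_p\le p$ be given. Then there is a geometrically
connected Galois cover of $\PP^1_\QQ$ with group~$\Gamma$, unramified at~$\infty$, whose branch points
are the following.
\begin{enumerate}[(a)]
\item Two points with an inertia generator of order~$4$ that maps to $\iota^{\pm1}$.
\item For each prime $p\mid b$, points with an inertia generator as in Lemma~\ref{lem:W}~(d). There
are $j_p(p-1)$ of them if $p$ is odd. If $p=2$ there are two, and both are rational.
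\item A number $\nu\ll b^3s(M)$ of points whose inertia group is a nontrivial subgroup of~$A$.
\end{enumerate}
\end{prop}

\begin{proof}
If $e$ is $4$ or an odd prime, there is a geometrically connected $\ZZ/e$-cover of $\PP^1_\QQ$ with
exactly $\varphi(e)$ branch points, all totally ramified (see \cite[Theorem~I.5.1]{MM} and
\cite[Section~2.2]{DR23}). For $e=2$ there is one with two rational branch points. Using
$\mathrm{PGL}_2(\QQ)$ we can move the branch points away from any given finite set.

Write $G_K$ for the absolute Galois group of a field~$K$. Adding the characters of such covers, with
pairwise disjoint branch loci avoiding~$\infty$, we obtain $\theta:G_{\QQ(x)}\to H$. Here we use one
cover for the factor $\ZZ/4$, one for the prime~$2$ if $b$ is even, and $j_p$ covers for each odd
$p\mid b$. The inertia groups generate~$H$, so $\theta$ defines a geometrically connected $H$-cover
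$X\to\PP^1_\QQ$. It has degree~$4b$ and at most $4+b^2$ branch points. Hence its genus satisfies
$g_X\ll b^3$.

Let $D$ be the least multiple of the fibre of~$X$ over~$\infty$ with $\deg D\ge2g_X+1$. It is very
ample, so no $h\ne1$ in~$H$ fixes all of $H^0(X,\mathcal O(D))$. As $\QQ$ is infinite, there is
$u\in\QQ(X)$ with
$$\deg u\ll b^3\qquad\text{and}\qquad u\circ h\ne u\ \text{ for all }h\ne1.$$
The function $u\circ h-u$ is then nonconstant, because $h$ has finite order.

Adding one character for each prime $m\mid M$, we get in the same way an $A$-cover of $\PP^1_\QQ$ with
branch locus $S_0\subset\mathbb A^1$, where $|S_0|\le s(M)$. For $c\in\QQ$ let
$\lambda:G_{\QQ(X)}\to A$ be its pull-back by $u+c$, and put $Y:=(u+c)^{-1}(S_0)$. Consider the set
consisting of the ramification points of~$u$ and of $X\to\PP^1$, the points above~$\infty$, and the
points~$y$ with $u(hy)-u(y)\in S_0-S_0$ for some $h\ne1$. This set is finite and independent of~$c$, so
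we can choose~$c$ such that $Y$ avoids it. Then $\lambda$ is ramified exactly at~$Y$, its inertia groups
generate~$A$, and the translates $hY$, $h\in H$, are pairwise disjoint.

Let $G_{\QQ(x)}$ act on~$A$ through $\eta\circ\theta$, and let $\kappa$ be a cocycle representing the
corestriction of~$\lambda$ in $H^1(G_{\QQ(x)},A)$. Then $\Theta:=(\kappa,\theta)$ is a homomorphism
$G_{\QQ(x)}\to\Gamma$. Its restriction to $G_{\QQ(X)}$ is $\sum_{h\in H}h\cdot\lambda$, and the summands
are ramified on the disjoint translates of~$Y$. So this restriction is ramified exactly on $HY$, and its
inertia groups generate~$A$. It follows that $\Theta$ is geometrically surjective. The image of~$Y$
in~$\PP^1$ gives the $\nu=|Y|\le s(M)\deg u$ points in~(c). At every other point the inertia group
of~$\Theta$ meets $A$ trivially, so it maps isomorphically onto that of~$\theta$.
\end{proof}

\section{Orthogonal sheaves of prescribed conductor}\label{sec:conductor}

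In this short section we turn $W$ into an orthogonal sheaf whose conductor is any sufficiently large
even number. This is where the hypothesis that $b$ is squarefree is essential.

\begin{lem}\label{lem:E}
Let $S\subset\mathbb A^1(\overline\QQ)$ be finite, let $S'\subseteq S$ be empty or consist of one
rational point, and let $f\ge32$. There is an $\FF_\ell$-sheaf $\cE$ of rank two, with determinant
$\FF_\ell(1)$ and conductor~$f$, such that:
\begin{enumerate}[(a)]
\item $\cE$ is unramified at $\infty$ and on $S\setminus S'$;
\item inertia acts by a nontrivial transvection on~$S'$ and at some point outside~$S$;
\item the geometric image of~$\cE$ is $\SL_2(\FF_\ell)$.
\end{enumerate}
\end{lem}

\begin{proof}
The $\ell$-torsion of the Legendre family of elliptic curves has determinant $\FF_\ell(1)$ and geometric
image $\SL_2(\FF_\ell)$. Its local monodromy is a nontrivial transvection at $0$ and~$1$, and the
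negative of one at~$\infty$. We pull it back by a rational function~$\phi$.

Write $f=4j-i$ with $0\le i\le3$ and $j\ge8$. Choose coprime monic polynomials $P_0,P_\infty$ of
degree~$j$ with rational roots. All roots are to be simple, except for $i$ double roots of~$P_0$. All
roots are to lie outside~$S$, except that the point of~$S'$, if there is one, is a simple root of~$P_0$.
Put $\phi:=cP_0/P_\infty$. For all but finitely many $c\in\QQ\setminus\{0,1\}$, the fibre $\phi^{-1}(1)$
consists of $j$ distinct points outside~$S$. Since $\ell$ is odd, the pull-back $\cE$ has conductor
$(j-i)+j+2j=f$, and it satisfies (a) and~(b).

All ramification indices of~$\phi$ above~$0$ divide~$2$. So the square of a loop around~$0$ acts
trivially on the sheets of~$\phi$, and so do all its conjugates. The geometric image of~$\cE$ therefore
contains all conjugates of a nontrivial transvection. These generate $\SL_2(\FF_\ell)$.
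\end{proof}

\begin{prop}\label{prop:R}
There is an absolute constant~$C$ such that for every even $n\ge Cb^4s(M)$ there is an $\FF_q$-sheaf
$\cR$ of rank $4b$ and conductor~$n$ with the following properties.
\begin{enumerate}[(a)]
\item $\cR$ is unramified at~$\infty$ and its geometric image is absolutely irreducible.
\item There is a perfect symmetric pairing $\cR\times\cR\to\FF_q(1)$.
\item If $\cR^{(j)}$ is geometrically isomorphic to~$\cR$, then $d\mid j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cW$ be the sheaf given by~$W$ and the cover of Proposition~\ref{prop:cover}, and let $S$ be its
branch locus. Let $S'$ be empty or, if $b$ is even, possibly one of the two rational branch points of
order~$2$. Put $\epsilon:=|S'|$. Take $\cE$ as in Lemma~\ref{lem:E} and set
$\cR:=\cW\otimes_{\FF_\ell}\cE$.

The product of the two alternating pairings gives~(b). The geometric image of the pair $(\cW,\cE)$ in
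$\Gamma\times\SL_2(\FF_\ell)$ surjects onto both factors, and it contains $(1,T)$ for a nontrivial
transvection~$T$. Hence it is the whole product, which gives~(a). Restricting to $\Gamma\times1$ and
using Lemma~\ref{lem:W}~(b) gives~(c).

It remains to choose the parameters $j_p$, $\epsilon$ and~$f$. At a point of $S\setminus S'$ the drop
of~$\cR$ is twice that of~$\cW$. Outside~$S$ it is $2b$ times that of~$\cE$. At a point of~$S'$, inertia
acts by $g\otimes T$, where the involution~$g$ has two eigenspaces of dimension~$b$. The drop there
is~$3b$, which is $b$ less than the sum of the two separate contributions. Lemma~\ref{lem:W} (c)
and~(d) now give
\begin{equation}\label{eq:cond}
\cond(\cR)=4b\,(\nu+2+\mathbf 1_{2\mid b})+\sum_{p\mid b,\ p\text{ odd}}j_p\,(p-1)^2\,\frac{4b}{p}
\ -\ \epsilon b+2bf .
\end{equation}
Modulo an odd prime $p\mid b$ the right hand side is $4j_pb/p$. Since $b$ is squarefree, we can choose
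$j_p$ to make this congruent to~$n$. If $b$ is odd, the right hand side is even. If $b$ is even, it is
congruent to $2\epsilon$ modulo~$4$, and we choose $\epsilon$ with $2\epsilon\equiv n\pmod4$. With these
choices $\cond(\cR)\equiv n\pmod{2b}$, whatever $f$ is. The terms of \eqref{eq:cond} other than $2bf$ do
not depend on~$f$ and are $O(b^4s(M))$. So some $f\ge32$ gives $\cond(\cR)=n$.
\end{proof}

\section{Huge image of the middle convolution}\label{sec:huge}

In this section we prove Theorem~\ref{thm:main3}. The middle convolution of~$\cR$ is the cohomology of a
family of quadratic twists of~$\cR$. Because of the elliptic curve it has even weight, so that the
cyclotomic character drops out of the multiplier. Even weight is exploited in a similar way in
\cite{Zy} and~\cite{DR23}.

Let $\cR$ be an $\FF_q$-sheaf of rank $w\ge2$ on $U=\mathbb A^1_\QQ\setminus\{x_1,\dots,x_s\}$ which
satisfies Proposition~\ref{prop:R}~(a). Its middle convolution with the quadratic character is the sheaf
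$\cV$ on~$U$ with stalks
$$\cV_t=H^1\big(\PP^1_{\overline\QQ},\,j_*(\cR\otimes\mathcal L_t)\big).$$
Here $\mathcal L_t$ is the rank one sheaf of $\sqrt{t-x}$, and $j$ is the inclusion of
$U\setminus\{t\}$. Let $A_1,\dots,A_s$ and $B_1,\dots,B_s$ be the actions on $\cR$ and on~$\cV$ of a
standard system of loops around the~$x_i$.

\begin{prop}[Katz, Dettweiler--Reiter]\label{prop:MC}
\begin{enumerate}[(a)]
\item $\cV$ has rank $\cond(\cR)=\sum_i\rk(A_i-1)$, and its geometric image is absolutely irreducible.
\item $\rk(B_i-1)\le\rk(A_i-1)$ for all~$i$, and $\rk(B_1\cdots B_s+1)\le w$.
\item If $\cV^{(j)}$ is geometrically isomorphic to~$\cV$, then $\cR^{(j)}$ is geometrically isomorphic
to~$\cR$.
\item A perfect symmetric pairing $\cR\times\cR\to\FF_q(1)$ induces a perfect alternating pairing
$\cV\times\cV\to\FF_q$.
\end{enumerate}
\end{prop}

\begin{proof}
The construction is that of~\cite{Katz}. For general coefficients, and for the identification of $(B_i)$
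with the tuple $\mathrm{MC}_{-1}(A_1,\dots,A_s)$ of~\cite{DR00}, see \cite{DWe} and~\cite{Det}. Parts (a)
and~(b) are the dimension formula, the irreducibility theorem and the rank formulas of
\cite[Sections 2--4]{DR00}, which hold over any field; note that $A_1\cdots A_s=1$. It is also shown
there that $\mathrm{MC}_{-1}\circ\mathrm{MC}_{-1}$ returns the given irreducible tuple, up to
conjugation. As $\mathrm{MC}_{-1}$ commutes with automorphisms of the coefficient field, (c) follows.
Part~(d) is Poincar\'e duality: the cup product on $H^1$ is antisymmetric, and it takes values in
$H^2(\PP^1_{\overline\QQ},\FF_q(1))=\FF_q$.
\end{proof}

The $B_i$ need not be transvections, so the classification in \cite{partII} does not apply. We use the
following result in its place.

\begin{thm}[Guralnick--Saxl {\cite[Theorem~7.1]{GS}}]\label{thm:GS}
Let $n>10$ and let $G\subset\GL_n(\Fbar)$ be finite, irreducible, primitive and tensor indecomposable.
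Assume that $0<\rk(g-1)\le\sqrt n/2$ for some $g\in G$. Then $G$ has a normal subgroup which is either an
alternating group acting on its fully deleted permutation module, or a classical group $\SL_n$,
$\mathrm{SU}_n$, $\Sp_n$ or $\Omega_n$ over a finite subfield of~$\Fbar$ acting on its natural module.
\end{thm}

\begin{prop}\label{prop:huge}
Assume that $\cR$ satisfies (a), (b) and~(c) of Proposition~\ref{prop:R}, and that
$n:=\cond(\cR)\ge4w^2$. Then the image of $\pi_1(U)$ on~$\cV$ and the geometric image are both equal to
$\Sp_n(\FF_q)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:MC}~(d) both images lie in $\Sp_n(\FF_q)$. So it suffices to treat the
geometric image $G=\langle B_1,\dots,B_s\rangle$, which acts irreducibly on $V:=\Fbar^{\,n}$.

We first show that $G$ is primitive. Suppose that it permutes the summands of
$V=V_1\oplus\dots\oplus V_N$, where $N\ge2$. The action is transitive, and the summands have dimension
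$a=n/N$. Let $c(g)$ be the number of cycles of $g\in G$ on the summands. Any eigenspace of~$g$ has
dimension at most $a\,c(g)$, since its vectors are determined by one component in each cycle. Hence
$\rk(g\pm1)\ge a(N-c(g))$. Some $B_i$ moves a summand, so $a\le w$. The Riemann--Hurwitz formula gives
$$\sum_i\big(N-c(B_i)\big)+\big(N-c(B_1\cdots B_s)\big)\ge2N-2.$$
Multiplying by~$a$ and using Proposition~\ref{prop:MC} (a) and~(b), we get $n+w\ge2n-2a$. Thus
$n\le3w$, a contradiction.

Next suppose that $G\subseteq\GL(V_1)\otimes\GL(V_2)$ with $2\le\dim V_1\le\dim V_2$. By
irreducibility, some $B_i=g_1\otimes g_2$ has $g_1$ nonscalar. Putting $g_2$ in triangular form shows
that $\rk(B_i-1)\ge\dim V_2\ge\sqrt n>w$, which is impossible.

Since $w\le\sqrt n/2$, Theorem~\ref{thm:GS} applies. The normal subgroup $G_0$ that it provides is
irreducible and preserves an alternating form. The groups $\SL_n$ and $\mathrm{SU}_n$ preserve no
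nonzero bilinear form. For $\Omega_n$ and the alternating groups, the invariant form is symmetric. As
$\ell$ is odd, it follows that $G_0=\Sp_n(\FF_{\ell^j})$ in a suitable basis of~$V$, for some~$j$.

It remains to identify the field. As in \cite{partI}, this is done by means of inner twists.
Conjugation by~$B_i$ preserves the $\FF_{\ell^j}$-algebra $M_n(\FF_{\ell^j})$ spanned by~$G_0$. By the
Skolem--Noether theorem, $B_i=\mu_iC_i$ with $\mu_i$ a scalar and $C_i\in\GL_n(\FF_{\ell^j})$. Now
$\mu_i^{-1}$ is an eigenvalue of~$C_i$ of multiplicity at least $n-w>n/2$. It therefore equals all its
conjugates, and lies in $\FF_{\ell^j}$. So every $B_i$ has entries in $\FF_{\ell^j}$, and $\cV^{(j)}$ is
geometrically isomorphic to~$\cV$. Propositions \ref{prop:MC}~(c) and \ref{prop:R}~(c) give $d\mid j$.
Hence $|G|\ge|G_0|\ge|\Sp_n(\FF_q)|$, and $G=\Sp_n(\FF_q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
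We may assume $C\ge64$. Apply Proposition~\ref{prop:huge} to the sheaf of Proposition~\ref{prop:R}, for
which $w=4b$. The kernel of $\pi_1(U)\to\Sp_n(\FF_q)$ defines the required extension of~$\QQ(t)$.
\end{proof}

\begin{rem}
Take $\ell=3$ and $M=13\cdot11\cdot23\cdot47\cdot59\cdot83$. The order of~$3$ modulo~$M$ is
$d=3\cdot5\cdot11\cdot23\cdot29\cdot41=4512255$, so $b=1$. In Proposition~\ref{prop:cover} we can take
$X=\PP^1$ and $\deg u=1$, which gives $\nu=230$. Then \eqref{eq:cond} reads $n=928+2f$. Thus
$\Sp_n(\FF_{3^{4512255}})$ is regular over~$\QQ$ for all even $n\ge992$.
\end{rem}

\section{Small auxiliary primes}\label{sec:primes}

In this section we find the prime factors of~$M$. The notation is independent of that of the previous
sections, except that $\ell$ is still a fixed odd prime. The idea of sieving first and then replacing a
prime variable by a rough one is taken from~\cite{OAI}. Primes in a fixed class to almost all moduli are
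also discussed in~\cite{Sh}. For us such a statement is only a tool, and we prove exactly the version
that we need.

\begin{defi}\label{defi:good}
A prime~$r$ is \emph{good} if there is a prime $m\ne\ell$ with $m\le3r\exp(\sqrt{\log r})$ such that
$m-1$ is squarefree and $r$ divides the order of~$\ell$ modulo~$m$. Otherwise $r$ is \emph{bad}.
\end{defi}

We start by quoting two estimates. Let $x$ be large, $L:=\log x$ and $y:=\exp(L^{0.24})$. An integer is
\emph{$\xi$-rough} if it has no prime factor $\le\xi$, and we put $V(\xi):=\prod_{p\le\xi}(1-1/p)$. For
fixed $0.1<a_1<\dots<a_K<0.2$, let $\cP_i$ be the set of primes in $[\exp(L^{a_i}),\exp(2L^{a_i})]$, and
let $\cP$ be the union of the~$\cP_i$. Note that $\sum_{p\in\cP_i}1/p\to\log2$. Let $\omega_i(h)$ be the
number of primes of~$\cP_i$ dividing~$h$, and put
$$w(h):=\prod_{i=1}^K\omega_i(h)\,2^{1-\omega_i(h)}\in[0,1].$$

\begin{thm}[OpenAI {\cite[Section~3]{OAI}}]\label{thm:typeII}
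Fix $\delta,D>0$, and let $K$ be sufficiently large in terms of $\delta$ and~$D$. Let
$H_1,H_2\ge x^\delta$ with $H_1H_2\asymp x$, and let $I\subseteq[H_1,2H_1]$ be an interval. Let $F$ satisfy
$|F|\le1$ and $F(ph)=F(h)$ for all $p\in\cP$ and all~$h$. Let $|\gamma_v|\le1$, with $\gamma$ supported on
the $y$-rough integers in $[H_2,2H_2]$. Then
$$\sum_{m\in I}\sum_v\Big(\mathbf 1_{m\text{ prime}}-\frac{\mathbf 1_{m\ y\text{-rough}}}{V(y)\log m}\Big)
\gamma_v\,F(mv-1)\,w(mv-1)\ll xL^{-D}.$$
The implied constant depends only on the fixed parameters.
\end{thm}

This is the `one-sided marked Type~II estimate' of~\cite{OAI}, with damping parameter $1/2$ and without
the archimedean twist. We have left out a constant normalising factor of size $\asymp1$ from the weight.

A sequence $\beta$ supported on $(N,2N]$ is \emph{Siegel--Walfisz} if for every $A>0$ one has
$$\sum_{\substack{c\in J,\ (c,k')=1\\c\equiv a\ (k)}}\beta(c)
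-\frac1{\varphi(k)}\sum_{\substack{c\in J\\(c,kk')=1}}\beta(c)\ll_A\tau(k')\,N(\log N)^{-A},$$
uniformly in intervals~$J$, in $k,k'\ge1$ and in $a$ prime to~$k$.

\begin{thm}[Fouvry--Radziwi\l\l\ {\cite[Corollary~1.1]{FR}}]\label{thm:typeI}
Fix $\varepsilon>0$. Let $\alpha$ and $\beta$ be bounded by~$1$ and supported on $(Y,2Y]$ and $(N,2N]$,
where $YN/2\le x\le4YN$. Assume that $\beta$ is Siegel--Walfisz and that
$\exp(L^\varepsilon)\le N\le Q^{-11/12}x^{17/36-\varepsilon}$. Then for every $A>0$
$$\sum_{Q\le k\le2Q}\Big|\sum_{\substack{x<rc\le2x\\rc\equiv-1\ (k)}}\alpha(r)\beta(c)
-\frac1{\varphi(k)}\sum_{\substack{x<rc\le2x\\(rc,k)=1}}\alpha(r)\beta(c)\Big|\ll_AxL^{-A}.$$
\end{thm}

\begin{setup}\label{setup:sieve}
\begin{itemize}
\item $Y$ is large, $N:=\exp(\sqrt{\log Y})$ and $x:=YN$.
\item $\cB$ is a set of primes in $(Y,2Y]$ with $|\cB|\ge Y/(\log Y)^2$.
\item $u$ is a large absolute constant, to be chosen below, and $z:=x^{1/(2u)}$.
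\item $K$ and the $a_i$ are fixed so that Theorem~\ref{thm:typeII} holds with $\delta=1/(4u)$ and $D=20$.
\item $F(h):=1$ if $h$ is even, has a prime factor in~$\cB$, and is not divisible by the square of a
prime outside~$\cP$. Otherwise $F(h):=0$. Clearly $F(ph)=F(h)$ for $p\in\cP$.
\item $a(h):=F(h)w(h)$ for $x<h\le2x$, and $a(h):=0$ otherwise.
\end{itemize}
All estimates below are uniform in~$\cB$.
\end{setup}

\begin{lem}\label{lem:level}
We have $\sum_ha(h)\gg xL^{-2}$ and, for every $A>0$,
$$\sum_{k\le x^{0.51}}\Big|\sum_{h\equiv-1\ (k)}a(h)-\frac1{\varphi(k)}\sum_{(h,k)=1}a(h)\Big|\ll xL^{-A}.$$
\end{lem}

\begin{proof}
Put $\beta(c):=w(c)$ if $c$ is even and not divisible by the square of a prime outside~$\cP$, and
$\beta(c):=0$ otherwise. As $2N<Y$, we have $a=\mathbf 1_\cB*\beta$ on $(x,2x]$, and only the values
$\beta(c)$ with $N/2<c\le2N$ occur.

Write $\beta=1*g$. The $k$-th finite difference at~$0$ of $j\mapsto j2^{1-j}$ is $k(-1/2)^{k-1}$. So
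$|g|\le1$. Moreover, $g$ is supported on the integers $2^is_1s_2^2$ with $i\in\{1,2\}$ and $s_1$ a
squarefree product of primes of~$\cP$. For $\sigma:=L^{-0.2}$ and $p\in\cP$ we have $p^\sigma\le e^2$.
Hence $\sum_s|g(s)|s^{\sigma-1}\ll1$, and
$$\sum_{s>\sqrt N}\frac{|g(s)|}s\ll N^{-\sigma/2}\ll\exp(-L^{1/4}).$$
Thus, on $[1,2N]$, the sequence $\beta$ differs from $c\mapsto\sum_{s\mid c,\,s\le\sqrt N}g(s)$ by a
sequence of $\ell^1$-norm $O(N\exp(-L^{1/4}))$.

For a single~$s$, the multiples of~$s$ contribute $O(\tau(k'))$ to the Siegel--Walfisz discrepancy, by
M\"obius inversion. So the restrictions of~$\beta$ to $(N/2,N]$ and to $(N,2N]$ are Siegel--Walfisz. Since
$\frac{11}{12}\cdot0.51<\frac{17}{36}$, Theorem~\ref{thm:typeI} gives the second assertion.

The same approximation shows that the mean of~$\beta$ on $(x/r,2x/r]$ is $\sum_sg(s)/s+o(1)$ for
$r\in\cB$. This sum is the mean value of~$\beta$ on all positive integers. It is at least the density
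of the~$c$ with $\beta(c)\ne0$ and $\omega_i(c)=1$ for all~$i$, hence at least
$$\frac14\prod_{p>2}(1-p^{-2})\ \prod_{i=1}^K\Big(\sum_{p\in\cP_i}\frac1p\Big)\prod_{p\in\cP}\Big(1-\frac1p\Big)\gg1.$$
Therefore $\sum_ha(h)\gg|\cB|N\ge xL^{-2}$.
\end{proof}

Let $\mathcal N$ be the set of $z$-rough integers $v\le3\sqrt x$, including $v=1$. For $v\in\mathcal N$,
$\xi\in\{y,z\}$ and even~$h$ we put
$$T(v,\xi):=\sum_{m\ \xi\text{-rough}}a(mv-1),\qquad
V_h(\xi):=\prod_{p\le\xi,\ p\nmid h}\Big(1-\frac1{p-1}\Big),\qquad
\Sigma:=\sum_ha(h)\frac{V_h(y)}{V(y)}.$$

\begin{lem}\label{lem:sieve}
We have $\Sigma\gg xL^{-2}$. Uniformly for $v\in\mathcal N$,
\begin{align*}
T(v,z)&=\big(1+O(e^{-u/100})+o(1)\big)\,\Sigma\,V(z)/v+\Delta(v,z),\\
T(v,y)&=\big(1+o(1)\big)\,\Sigma\,V(y)/v+\Delta(v,y).
\end{align*}
The constant in $O(e^{-u/100})$ is absolute, and $\sum_{v\in\mathcal N}|\Delta(v,\xi)|\ll xL^{-A}$ for
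every~$A$.
\end{lem}

\begin{proof}
The Euler factor of $V_h(\xi)/V(\xi)$ at~$p$ is $(1-1/p)^{-1}$ if $p\mid h$, and $1-(p-1)^{-2}$ otherwise.
For even $h\le2x$ this quotient is therefore $\gg1$, and its values at $\xi=y$ and $\xi=z$ differ by a
factor $1+O(L/y)$. The bound for~$\Sigma$ now follows from Lemma~\ref{lem:level}.

Let $\lambda_k^\pm$ be the upper and lower sieve weights of level $x^{1/200}$ for the primes $p\le\xi$
given by the fundamental lemma \cite[Lemma~6.3]{IK}. They satisfy $|\lambda_k^\pm|\le1$. As $v$ is
$\xi$-rough, $T(v,\xi)$ lies between the two sums
$$\sum_k\lambda_k^\pm\sum_{h\equiv-1\ (kv)}a(h).$$
The modulus $kv$ is at most $x^{0.51}$, and it determines $k$ and~$v$. So by Lemma~\ref{lem:level} we may
replace these sums by
$$\frac1{\varphi(v)}\sum_{(h,v)=1}a(h)\sum_{(k,h)=1}\frac{\lambda_k^\pm}{\varphi(k)},$$
with errors whose sum over~$v$ is $O(xL^{-A})$. For each even~$h$, the fundamental lemma evaluates the
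inner sum as $V_h(\xi)(1+O(e^{-s}))$, with $s=L/(200\log\xi)$ and an absolute constant. Here $s=u/100$ for
$\xi=z$, and $s\to\infty$ for $\xi=y$. Finally, $\varphi(v)=(1+o(1))v$, and dropping the condition
$(h,v)=1$ costs $O(xL^2/z)$ in total.
\end{proof}

\begin{lem}\label{lem:replace}
We have
$$\sum_{1<v\in\mathcal N}\ \sum_{p\text{ prime}}a(pv-1)\log p
=\frac1{V(y)}\sum_{1<v\in\mathcal N}T(v,y)+O(xL^{-8}).$$
\end{lem}

\begin{proof}
Let $\alpha_m$ be the expression in large brackets in Theorem~\ref{thm:typeII}. The difference between
the two main terms is $\sum_{v,m}\alpha_m\,a(mv-1)\log m$. Here $\sqrt x/3\le m\le3x/z$, so
$\alpha_m\ll1$. Cut the range of~$m$ into $O(L^{11})$ intervals $[m_0,m_0(1+L^{-10}))$. On each of them,
replace $\log m$ by $\log m_0$, and replace the condition $x<mv-1\le2x$ by $x<m_0v\le2x$.

There are $O(xL)$ pairs $(m,v)$, so the first change costs $O(xL^{-9})$. The second affects only pairs
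for which $mv$ is within $O(xL^{-10})$ of $x$ or~$2x$. There are $O(xL^{-9})$ of these, so it costs
$O(xL^{-8})$. Each nonempty piece is now $\log m_0$ times a sum as in Theorem~\ref{thm:typeII}, with
$H_1=m_0$ and $H_2=x/m_0\ge z/2$. The pieces add up to $O(L^{12}\cdot xL^{-20})$.
\end{proof}

\begin{prop}\label{prop:primes}
If $u$ is a sufficiently large absolute constant, then for all large~$Y$
$$\Pi:=\sum_{p\text{ prime}}a(p-1)\log p\ \ge\ \Sigma/2.$$
\end{prop}

\begin{proof}
We use Chebyshev's identity $\log n=\sum_{p\mid n}\log p$ for the squarefree $z$-rough integers~$n$,
weighted by $a(n-1)$. The $z$-rough $n\le2x+1$ which are not squarefree number $O(x/z)$. If $p>\sqrt x$,
then $n/p\in\mathcal N$. Hence
\begin{equation}\label{eq:cheb}
L\,T(1,z)\le\Pi+\sum_{z<p\le\sqrt x}T(p,z)\log p+\sum_{1<v\in\mathcal N}\sum_pa(pv-1)\log p+O(xL/z).
\end{equation}
By Mertens' theorems, $V(z)L\to2ue^{-\gamma}$ and $V(z)\sum_{z<p\le\sqrt x}(\log p)/p\to(u-1)e^{-\gamma}$,
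where $\gamma$ is Euler's constant. Let $\varpi$ be Buchstab's function. It satisfies
$(t\varpi(t))'=\varpi(t-1)$ for $t>2$, as well as $\varpi(2)=1/2$ and $\varpi(t)=e^{-\gamma}+O(e^{-t})$. The
asymptotic formula for the number of rough integers \cite[Chapter~III.6]{Ten} gives
$$\sum_{1<v\in\mathcal N}\frac1v\ \longrightarrow\ \int_1^u\varpi(t)\,dt=(u+1)\varpi(u+1)-1
=(u+1)e^{-\gamma}-1+O(ue^{-u}).$$
Now insert Lemmas \ref{lem:sieve} and~\ref{lem:replace} into \eqref{eq:cheb}. The additive error terms are
$o(\Sigma)$, and we obtain
$$\frac\Pi\Sigma\ge2ue^{-\gamma}-(u-1)e^{-\gamma}-\big((u+1)e^{-\gamma}-1\big)-O(ue^{-u/100})-o(1)
=1-O(ue^{-u/100})-o(1).$$
The implied constant is absolute, so the proposition follows.
\end{proof}

\begin{cor}\label{cor:bad}
For large~$Y$ there are fewer than $Y/(\log Y)^2$ bad primes in $(Y,2Y]$. In particular, the sum of the
reciprocals of the bad primes converges.
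\end{cor}

\begin{proof}
Otherwise we may take $\cB$ to be the set of bad primes in $(Y,2Y]$. By Proposition~\ref{prop:primes}
there are $\gg xL^{-3}$ primes~$m$ with $a(m-1)\ne0$. At most $O(x\exp(-L^{0.1}))$ of them have $m-1$
divisible by the square of a prime of~$\cP$. Those modulo which $\ell$ has order at most~$2N$ divide
$\prod_{j\le2N}(\ell^j-1)$, so there are $O_\ell(N^2)=x^{o(1)}$ of them.

Take a prime~$m$ that remains. Then $m-1=rc$ is squarefree, with $r\in\cB$ and $c\le2N$. The order
of~$\ell$ modulo~$m$ does not divide~$c$, so it is divisible by~$r$. Also
$m\le2x+1\le3r\exp(\sqrt{\log r})$. Hence $r$ is good, a contradiction. The second assertion follows by
summing over $Y=2^j$.
\end{proof}

\section{Application to the inverse Galois problem}\label{sec:IGP}

In this section we combine Theorem~\ref{thm:main3} with Corollary~\ref{cor:bad}.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
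Write $d=d_0d_1$, where $d_1$ is the product of the good primes that divide~$d$ exactly once. Then $d_0$
is prime to~$d_1$, and every good prime dividing~$d_0$ divides it at least twice. The reciprocals of all
integers with this last property have sum
$$\prod_{r\text{ bad}}\Big(1+\frac1r+\frac1{r^2}+\cdots\Big)
\prod_{r\text{ good}}\Big(1+\frac1{r^2}+\frac1{r^3}+\cdots\Big),$$
which is finite by Corollary~\ref{cor:bad}. So the upper density of the~$d$ with $d_0>T$ tends to zero as
$T\to\infty$. Let $\omega(d)$ be the number of primes dividing~$d$. Using also the theorem of Hardy and
Ramanujan, we may discard a set of density zero and assume that $d$ is large and
$$d_0\le\log\log d,\qquad\omega(d)\le2\log\log d.$$

By Zsigmondy's theorem there are primes $m'$ and $m''$ modulo which $\ell$ has order $3$ and~$3d_0$,
respectively. They satisfy $m',m''\le\ell^{3d_0}\le(\log d)^{3\log\ell}$. For each prime $r\mid d_1$ choose
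$m_r$ as in Definition~\ref{defi:good}. All these primes are odd and different from~$\ell$. Let $M$ be
their least common multiple. We check the hypotheses of Theorem~\ref{thm:main3}.

The order of~$\ell$ modulo~$M$ is divisible by~$d_0$ and by every $r\mid d_1$, which gives~(i). The order
of $q=\ell^d$ modulo $m'$ or~$m''$ divides~$3$. Its order modulo~$m_r$ divides the squarefree number
$(m_r-1)/r$. So $b$ is a least common multiple of squarefree numbers, which gives~(ii). Finally, $\ell$ has
odd order modulo~$m'$, which gives~(iii).

By the Cauchy--Schwarz inequality, $\sum_{r\mid d}\sqrt{\log r}\le\sqrt{\omega(d)\log d}$. Hence
$$b\le3\prod_{r\mid d_1}3\exp\big(\sqrt{\log r}\big)\le\exp\big(O(\sqrt{\log d\,\log\log d})\big).$$
Moreover,
$$s(M)\le2(\log d)^{3\log\ell}+3\,\omega(d)\,P(d)\exp\big(\sqrt{\log d}\big).$$
Therefore $Cb^4s(M)\le P(d)\exp((\log d)^{2/3})$ for large~$d$, and Theorem~\ref{thm:main3} applies.
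\end{proof}

Let $\rho$ be Dickman's function. It is positive and continuous, and $\rho(1)=1$. For $0<\alpha\le1$, the
integers~$d$ with $P(d)\le d^\alpha$ have density $\rho(1/\alpha)$ (see \cite[Chapter~III.5]{Ten}).

\begin{cor}\label{cor:density}
Let $\ell$ be an odd prime.
\begin{enumerate}[(a)]
\item Let $0<\alpha\le1$. The set of~$d$ such that $\Sp_n(\FF_{\ell^d})$ is regular over~$\QQ$ for all even
$n\ge d^\alpha$ has lower density at least $\rho(1/\alpha)$. For $\alpha=1$ it has density one.
\item The groups $\Sp_n(\FF_{\ell^d})$ and $\PSp_n(\FF_{\ell^d})$ are regular over~$\QQ$, and hence Galois
groups over~$\QQ$, for all but $o(X^2)$ of the pairs $(n,d)$ with $n$ even and $n,d\le X$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Let $0<\alpha'<\alpha$. By Theorem~\ref{thm:main2}, the set contains all~$d$ with $P(d)\le d^{\alpha'}$,
apart from a set of density zero. Now let $\alpha'$ tend to~$\alpha$.

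(b) Let $\alpha<1$. By~(a), the number of exceptional pairs is at most
$X^{1+\alpha}+(1-\rho(1/\alpha)+o(1))X^2$. Now let $\alpha$ tend to~$1$.
\end{proof}

\end{document}
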